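# Stable reduction of curves is automatic in codimension ≥ 3

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The moduli theory of varieties of general type rests on the notion of a *stable family* [KSB88, Kol23]. This is a flat, projective morphism with semi-log-canonical fibers and ample relative canonical class, such that the reflexive powers of the relative dualizing sheaf are flat and commute with base change. Kollár and Kovács [KK23] show that the last condition needs to be checked only in codimension $\le 2$ *on the fibers*.

We study the corresponding question *on the base*. Let $B$ be regular and $Z\subset B$ a closed subset of large codimension. Does a stable family over $B\setminus Z$ extend to $B$? Now the fibers over $Z$ are not given, and properness of the moduli stack supplies them only after altering $B$.

For maps to a general projective target no codimension is large enough, as $\mathbb A^{n+1}\setminus\{0\}\to\mathbb P^n$ shows. In relative dimension $0$, however, stable families are finite étale covers, and codimension $2$ suffices by Zariski–Nagata purity. Our main result settles relative dimension $1$. Stable curves may have any genus and any number of marked points.

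**Theorem 1.1.** *Let $B$ be a regular scheme and $Z\subset B$ a closed subset of codimension $\ge 3$. Then every stable curve over $B\setminus Z$ extends uniquely to a stable curve over $B$.*

The bound is sharp, mixed characteristic is allowed, and nothing is assumed about the discriminant.

For smooth curves codimension $2$ is enough, by Moret-Bailly [MB85]. De Jong and Oort [dJO97] extend stable curves that degenerate along a normal crossing divisor; see [Moc99, Sai04] for log regular bases. Stix [Sti05] and Cautis [Cau09] give extension criteria that assume trivial, respectively abelian, local monodromy. In Theorem 1.1 the control of the monodromy has to be proved.

In higher dimensions we treat families that, like curves, degenerate toroidally. Here we work over $\mathbb C$, and boundaries have rational coefficients.

**Definition 1.2.** Let $M$ be a smooth variety or Deligne–Mumford stack, and $D\subset M$ a normal crossing divisor. A stable family $(X_M,\Delta_M)\to M$ with $X_M$ normal is *toroidal* if there is a proper, representable, toroidal morphism $h:(W,\Gamma_W)\to (M,D)$ such that $W\setminus\Gamma_W$ is isomorphic over $M$ to a dense open subset of $X_M\setminus\operatorname{Supp}\Delta_M$.

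A stable family $(X,\Delta)\to U$ over a smooth variety is *of toroidal type* if $X$ is normal and the family is the pull-back of a toroidal one by a morphism $\phi:U\to M$ with $\phi(U)\not\subset D$.

**Theorem 1.3.** *Let $B$ be a smooth complex variety, $Z\subset B$ a closed subset, and $f:(X,\Delta)\to B\setminus Z$ a KSBA stable family of relative dimension $d\ge2$. Assume that*

(1.3.1) *$\operatorname{codim}(Z\subset B)\ge d+2$, and*

(1.3.2) *$f$ is of toroidal type.*

*Then $f$ extends uniquely to a KSBA stable family over $B$.*

**Remarks 1.4.**

(1.4.1) The bound is independent of the volume and of the coefficients of $\Delta$. The values of $d+2$ for $d=0,1$ are the sharp bounds above. We do not know if it is sharp for $d\ge2$.

(1.4.2) For toroidal morphisms see [AK00]; we do not require $h$ to be flat. The universal stable curve is toroidal. So is the relative canonical model of a weakly semistable family whose fibers over $M\setminus D$ are canonically polarized.

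(1.4.3) Assumption (1.3.2) cannot simply be dropped, by (1.6.3). We do not know whether some larger bound, depending only on $d$, works for all families with $\Delta=0$.

**1.5. Sketch of the proofs.** Consider first a stable curve over $\mathbb P^2$ with smooth generic fiber. Its nodes form a curve $\Sigma$ that is unramified over $\mathbb P^2$. The conormal bundle of $\Sigma$ is the product of the cotangent lines to the two branches, so it is nef. On the other hand, Galois covers of the fibers tell the nodes apart, and a connectedness theorem then forces each connected component of $\Sigma$ to be embedded. A plane curve has negative conormal bundle, so there are no nodes.

Over a punctured local base nodes do occur. The same argument shows that no new node appears along the last exceptional curve of a resolution of the moduli map, except at two points. This is too few for a nonconstant family over $\mathbb P^1$.

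The reduction to rational curves on a surface comes from [MB85, dJO97]. The use of connectedness follows Fulton's treatment of nodal plane curves [Ful80], and covers that separate boundary branches appear in [BP00].

For Theorem 1.3 we adapt the vanishing argument of [Mig95, Kov96]. It shows that relative log canonical forms lift to absolute logarithmic forms, even over $Z$, and this implies local stability.

**Example 1.6.**

(1.6.1) The curves $y^2=x^3+ax+b$ are stable over $\mathbb A^2_{\mathbb C}\setminus\{0\}$, and their $j$-invariant is indeterminate at the origin. So Theorem 1.1 fails in codimension $2$.

(1.6.2) Normality of $B$ is not enough in any codimension: take a normal cone over the base of a complete, nonisotrivial family.

(1.6.3) For $e\gg0$, the members of a general $\mathbb P^3\subset|\mathcal O_{\mathbb P^3}(e)|$ have only $A_1$, $A_2$ and $A_3$ singularities. We get a stable family of surfaces over $\mathbb A^4\setminus\{0\}$ that does not extend.

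**Corollary 1.7.** *Over any field, every stable curve over $\mathbb P^n$ is isotrivial if $n\ge2$. Over $\mathbb C$, every stable family of toroidal type and relative dimension $d\ge2$ over $\mathbb P^n$ is isotrivial if $n>d$.*

*Proof.* The pull-back to $\mathbb A^{n+1}\setminus\{0\}$ extends. The moduli map is then constant on every line through the origin, hence constant. ∎

For smooth families over complements of normal crossing divisors with few components, Viehweg and Zuo [VZ02] prove isotriviality without a toroidal hypothesis. In Corollary 1.7 the number of components is arbitrary.

The normal crossing hypothesis of de Jong and Oort is also needed only in codimension $2$.

**Corollary 1.8.** *Let $B$ be regular and $D\subset B$ a divisor that has normal crossings at all codimension $2$ points of $B$. If a smooth stable curve over $B\setminus D$ has stable reduction at the generic points of $D$, then it extends to a stable curve over $B$.*

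*Proof.* By [dJO97, Moc99] it extends over an open set containing all points of codimension $\le2$. Apply Theorem 1.1. ∎

Over $\mathbb C$ this corollary can also be obtained from [LS84] and [Cau09].

**Notation 1.9.** $\overline{\mathcal M}$ is the stack over $\mathbb Z$ of stable curves of the given type, and $\overline M\subset\mathbb P^N_{\mathbb Z}$ is its coarse space. The diagonal of $\overline{\mathcal M}$ is finite. Hence extensions over normal bases are unique and can be constructed étale locally.

For a prime $\ell\ge3$, the normalization $\overline M[\ell]$ of $\overline{\mathcal M}_{\mathbb Z[1/\ell]}$ in the space of level $\ell$ structures is a projective scheme [Del85], [dJ96, 2.24].

For a stable curve $C\to Y$, let $\Sigma(C)$ be the scheme of nodes. It is finite and unramified over $Y$ and commutes with base change. Where $C$ has the étale local equation $xy=q$, the scheme $\Sigma(C)$ is identified with $(q=0)\subset Y$.

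## 2. Stable curves over punctured spectra

The first two lemmas are versions of the purity lemma [AV02, 2.4.1].

**Lemma 2.1.** *Let $A$ be a normal, strictly henselian local domain with fraction field $K$. Let $C$ be a stable curve over a dense open set $V\subset\operatorname{Spec}A$ whose moduli map extends to $\operatorname{Spec}A\to\overline M$. Then there is a torsor $P\to V$ under a finite group with the following property. For a finite extension $K'/K$, the curve $C_{K'}$ extends over the normalization $A'$ of $A$ in $K'$ iff $P(K')\ne\emptyset$.*

*Proof.* By [AV02, 2.2.3], $\overline{\mathcal M}\times_{\overline M}\operatorname{Spec}A=[F/G]$, where $G$ is a finite group and $F$ is finite over $A$. Thus $C$ gives a $G$-torsor $P\to V$ with an equivariant map to $F$. If $C_{K'}$ extends, then $P_{K'}$ is trivial because $A'$ is strictly henselian. Conversely, a $K'$-point of $P$ gives a $K'$-point of $F$, and this extends to $A'$. ∎

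**Lemma 2.2.** *Let $(R,\mathfrak m)$ be a regular local ring of dimension $\ge2$, and $C$ a stable curve over its punctured spectrum $U$.*

(2.2.1) *$C$ extends over $R$ iff the moduli map $U\to\overline M$ does.*

(2.2.2) *Let $R\to R'$ be a local homomorphism to a regular local ring of dimension $\ge2$ whose maximal ideal is $\mathfrak mR'$. Then $C$ extends over $R$ iff its pull-back extends over $R'$.*

*Proof.* For (2.2.1) we may assume that $R$ is strictly henselian. Then the torsor of Lemma 2.1 is trivial by Zariski–Nagata purity.

Since $\operatorname{Pic}U=0$, the map $U\to\mathbb P^N$ is given by elements $a_0,\dots,a_N\in R$ without a common zero on $U$. It extends iff one of them is a unit. The same holds over $R'$, which proves (2.2.2). ∎

**Lemma 2.3.** *A stable curve $C$ over a normal, integral, simply connected Noetherian scheme $V$ is obtained by gluing, along marked sections, stable curves with smooth generic fibers.*

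*Proof.* A connected component of $\Sigma(C)$ that dominates $V$ is étale over $V$ by [SGA1, I.9.11], so it is a section. The two branches along it form a trivial double cover. Separate the branches along all such sections and mark their preimages. The Stein factorization of the resulting curve is étale over $V$, hence trivial. Its connected components are the required curves. ∎

**Lemma 2.4.** *Let $k$ be algebraically closed and $C\to\mathbb P^1_k$ a stable curve with nonconstant moduli map. Then at least three fibers contain a node that is not a specialization of a node of the generic fiber.*

*Proof.* By Lemma 2.3 we may assume that the generic fiber is smooth. Suppose that $C$ is smooth over $\mathbb G_m$. Its pull-back to $\mathbb A^2\setminus\{0\}$ is stable, and smooth outside the coordinate axes. By the extension theorem for normal crossing discriminants ([dJO97], and [Moc99, Theorem A] for pointed curves), the moduli map extends to $\mathbb A^2$. So it is constant. ∎

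We also need a local connectedness statement. The proof uses big Cohen–Macaulay algebras so that it applies in mixed characteristic.

**Lemma 2.5.** *Let $(R,\mathfrak m,k)$ be a complete regular local ring of dimension $n\ge3$, with $k$ algebraically closed and punctured spectrum $U$. Let $S,T$ be integral schemes, finite over $U$. Assume that $T\to U$ is surjective and that the image of $S$ is a divisor. Then $S\times_UT$ is connected.*

*Proof.* After normalizing, $S$ and $T$ are the punctured spectra of normal, complete local domains $A$ and $A'$ that are finite over $R$. As $\dim A\ge2$, we have $H^0(S,\mathcal O_S)=A$.

By the existence of big Cohen–Macaulay algebras, completed in [And18], there is an $A'$-algebra $Q$ that is faithfully flat over $R$. Localizing at a prime over $\mathfrak m$, we may assume that $Q$ is local. Then
$$H^n_{\mathfrak m}(Q)=H^n_{\mathfrak m}(R)\otimes_RQ\ne0 .$$
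By [Hoc94, 2.4 and 2.12], it follows that $\operatorname{Hom}_{A'}(Q/\mathfrak pQ,A'/\mathfrak p)\ne0$ for every prime $\mathfrak p\subset A'$. Hence $\operatorname{Spec}Q\to\operatorname{Spec}A'$ is surjective, and so is $S\times_R\operatorname{Spec}Q\to S\times_UT$.

By flat base change, the ring of functions on $S\times_R\operatorname{Spec}Q$ is $A\otimes_RQ$. This ring is finite over $Q$, and its closed fiber is local because $A$ has residue field $k$. So it is a local ring, and $S\times_R\operatorname{Spec}Q$ is connected. ∎

## 3. Nodes and monodromy

**Assumptions 3.1.** In this section $R$ and $U$ are as in Lemma 2.5, and $C\to U$ is a stable curve with smooth generic fiber. The connected components of $\Sigma(C)$ are $\Sigma_1,\dots,\Sigma_m$, where $m\ge0$. The letter $\ell$ denotes a prime $\ge3$ that is invertible in $R$.

We use repeatedly that a finite, dominant morphism from an integral scheme to a normal Noetherian scheme is universally open [EGA IV, 14.4.4].

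**3.2. Twisted covers.** Let $G$ be a finite $\ell$-group and $\mathcal H_G$ the stack of balanced twisted $G$-covers of stable pointed curves. The morphism $\mathcal H_G\to\overline{\mathcal M}_{\mathbb Z[1/\ell]}$ is flat, proper and quasi-finite [ACV03, §3].

For a stable curve $C_Y$ over a Noetherian $\mathbb Z[1/\ell]$-scheme $Y$, let $H_G(Y)$ be the coarse space of $Y\times_{\overline{\mathcal M}}\mathcal H_G$. It is finite and universally open over $Y$. Its formation commutes with base change up to universal homeomorphism.

Near a node, a twisted curve has the form $[(zw=t)/\mu_e]$. The index $e$ defines a locally constant function
$$e:\Sigma(C_Y)\times_YH_G(Y)\to\mathbb N,\tag{3.2.1}$$
which is compatible with base change.

**Lemma 3.3.** *Let $\nu\ne\nu'$ be nodes of a stable curve over an algebraically closed field of characteristic $\ne\ell$. Then there are a finite $\ell$-group $G$ and a balanced twisted $G$-cover with different indices at $\nu$ and $\nu'$.*

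*Proof.* The curve lies in the image of a gluing morphism from a product $\mathcal N$ of stacks of stable curves over $\mathbb Z[1/\ell]$, and the two nodes extend to sections over $\mathcal N$. For fixed $G$, the locus in $\mathcal N$ where a suitable cover exists is open and closed by 3.2. Since $\mathcal N$ is connected, we may work over $\mathbb C$.

Let $F$ be a smoothing of the curve with its marked points removed, and let $a,b\subset F$ be the two vanishing cycles. A homomorphism $\rho:\pi_1(F)\to G$ gives a balanced twisted cover whose indices are the orders of $\rho(a)$ and $\rho(b)$. If exactly one of the cycles separates $F$, we call that one $a$.

Cut $F$ along $a$ and fill in two discs, obtaining $F'$. Suppose that $b$ bounds a disc in $F'$. If this disc contains at most one of the new discs, then $b$ bounds a disc in $F$ or is isotopic to $a$. Both contradict stability. If it contains both new discs, then $b$ separates $F$ and $a$ does not, which we excluded.

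Thus $b$ is nontrivial in the fundamental group of its component of $F'$. That group is a quotient of $\pi_1(F)$ in which $a$ is trivial. Fundamental groups of orientable surfaces are residually finite $\ell$-groups, so some $\rho$ has $\rho(a)=1\ne\rho(b)$. ∎

**Proposition 3.4.** *Under Assumptions 3.1 the following hold.*

(3.4.1) *Each $\Sigma_i\to U$ is a closed embedding, with image $(\delta_i=0)$ for some $0\ne\delta_i\in\mathfrak m$.*

(3.4.2) *Let $Y$ be a normal, integral, Noetherian $R$-scheme with $Y_U\ne\emptyset$. Let $C_Y\to Y$ be a stable curve extending $C\times_UY_U$. Then the closures of the $\Sigma_i\times_UY_U$ in $\Sigma(C_Y)$ are pairwise disjoint.*

*Proof.* Let $T$ be an irreducible component of some $H_G(U)$; it surjects onto $U$. Applying Lemma 2.5 to the irreducible components of $\Sigma_i$ shows that $\Sigma_i\times_UT$ is connected. So (3.2.1) takes a single value $e_i(T)$ on it.

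By Lemma 3.3, two distinct nodes of a geometric fiber cannot both lie on $\Sigma_i$. Thus $\Sigma_i\to U$ is finite, unramified and radicial, hence a closed embedding. Its image is a Cartier divisor, which is principal since $R$ is factorial. This proves (3.4.1).

Fix $i\ne j$. Since $\dim R\ge3$, the set $(\delta_i=\delta_j=0)$ meets $U$. Lemma 3.3, applied over such a point, gives $G$ and $T$ with $e_i(T)\ne e_j(T)$.

Choose a point of $H_G(Y)$ that lies over the generic point of $Y$ and maps into $T$. Let $T'$ be its closure. Then $T'_U$ maps into $T$, and
$$\Sigma(C_Y)\times_YT'\to\Sigma(C_Y)$$
is open and surjective. Suppose that $\nu\in\Sigma(C_Y)$ lies in both the $i$th and the $j$th closure. Take a point above $\nu$, and an open neighborhood of it on which $e$ is constant. The image of this neighborhood meets both $\Sigma_i\times_UY_U$ and $\Sigma_j\times_UY_U$. Hence $e_i(T)=e_j(T)$, a contradiction. ∎

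**3.5. The conormal bundle of the nodes.** For any stable curve $C_Y\to Y$, let $\mathcal L$ be the line bundle on $\Sigma(C_Y)$ given by the tensor product of the cotangent lines to the two branches. It commutes with base change. It has non-negative degree on every proper curve, because the $\psi$-classes are nef in all characteristics [Kee99, 0.4].

In local coordinates $xy=q$, the rule $dx\otimes dy\mapsto q$ defines a canonical map $\mathcal L\to(q)/(q^2)$; see [Knu83]. This map is compatible with base change, and it is an isomorphism if $q$ is not a zero divisor. Thus $\delta_i$ determines a nowhere vanishing section
$$s_i=\frac{\delta_i}{q}\,dx\otimes dy\in H^0(\Sigma_i,\mathcal L).\tag{3.5.1}$$

The next lemma says that $s_i$ cannot acquire a zero over the closed point.

**Lemma 3.6.** *Let $R\to V$ be a local homomorphism to a DVR whose generic point maps to $\Sigma_i$. Assume that the pull-back of $C$ extends to a stable curve $C_V$, and extend the node to a section $\operatorname{Spec}V\to\Sigma(C_V)$. Then $s_i^{-1}$ is a regular section of $\mathcal L^{-1}$ over $\operatorname{Spec}V$.*

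*Proof.* Let $S$ be an irreducible component of $\Sigma_i$ containing the image of the generic point, and $\bar S\subset\operatorname{Spec}R$ its reduced closure. Using $\overline M[\ell]$ we find a normal projective alteration $S'\to\bar S$ over which $C|_S$ extends to a stable curve. The node extends too, since $\Sigma(C_{S'})$ is finite over $S'$.

Now $s_i$ is a rational section of $\mathcal L|_{S'}$. Its divisor is nef over $\bar S$ and is supported over the closed point. Since $\dim\bar S\ge2$, this divisor is exceptional over the Stein factorization of $S'\to\bar S$. By the negativity lemma [BMP+23, 2.14], $\operatorname{div}(s_i)\le0$. Thus $s_i^{-1}$ is regular on $S'$.

After replacing $V$ by a valuation ring dominating it, $\operatorname{Spec}V\to\bar S$ lifts to $S'$. The claim follows from the uniqueness of stable extensions. ∎

**Proposition 3.7.** *Let $R\to V$ be a homomorphism to a DVR whose generic point maps to $U^\circ:=U\setminus\bigcup_i\Sigma_i$. Then the pull-back of $C$ has stable reduction over $V$.*

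*Proof.* Let $J$ be the Jacobian of $C$ over $U^\circ$, and $\Pi$ the monodromy group of $J[\ell]$. We claim that $\Pi$ is an $\ell$-group. The argument is that of [Ful80].

Let $T\to U$ be the corresponding normal Galois cover. Since $C$ is stable over $U$, the Picard–Lefschetz formula [SGA7, XV] shows that the inertia group $I_t$ of every point $t\in T$ is an abelian $\ell$-group.

Let $S$ be the normalization of a prime divisor in $U$. The irreducible components of $S\times_UT$ correspond to the prime divisors $P\subset T$ above that divisor. Suppose that the components corresponding to $P$ and $P'$ meet at a point over $t\in T$. Since $S$ is geometrically unibranch, $P$ and $P'$ have branches at $t$ that lie over the same prime of the strict henselization of $U$. These branches are conjugate under $I_t$. As $I_t$ is abelian and contains the inertia group $I_P$, we get $I_P=I_{P'}$.

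By Lemma 2.5, all the $I_P$ above a given divisor therefore coincide, so each $I_P$ is normal in $\Pi$. By Zariski–Nagata purity the $I_P$ generate $\Pi$. A finite group generated by normal $\ell$-subgroups is an $\ell$-group, which proves the claim.

We may assume that $V$ is strictly henselian, with fraction field $K$. Since $\overline M[\ell]$ is a proper scheme, the curve acquires stable reduction over $K(J[\ell])$. By the claim, this extension has $\ell$-power degree. Using two different primes $\ell$, we see that the torsor of Lemma 2.1 splits over two extensions of coprime degrees. Hence it is trivial. ∎

## 4. Extension of stable curves

*Proof of Theorem 1.1.* Local extensions glue, so there is a largest open subset of $B$ over which the curve $C$ extends. Suppose that it is not $B$, and localize at a generic point of its complement. We get a regular local ring $R$ of dimension $n\ge3$ and a stable curve over its punctured spectrum $U$ that does not extend.

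By (2.2.2) we may assume that $R$ is complete with algebraically closed residue field $k$. Then $U$ is simply connected. By Lemma 2.3 we may also assume that the generic fiber is smooth. Thus Assumptions 3.1 hold.

*Step 1: passing to a surface.* Since $k$ is infinite, there are regular parameters $t_1,\dots,t_n$ such that $\prod_i\delta_i$ is nonzero in $R_2:=R/(t_3,\dots,t_n)$. By Lemma 2.2, the moduli map $\operatorname{Spec}R_2\dashrightarrow\overline M$ is not a morphism.

Let $Y\to\operatorname{Spec}R_2$ be a shortest sequence of blow-ups of closed points that resolves it. The last exceptional curve $E\simeq\mathbb P^1_k$ is not contracted by $Y\to\overline M$. It meets the other exceptional curves in at most two points.

By Proposition 3.7, the curve extends over the generic points of all exceptional curves. By (2.2.1) it then extends over the remaining closed points. We obtain a stable curve $C_Y\to Y$.

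*Step 2: a new node.* By Lemma 2.4, there is a closed point $p\in E$, lying on no other exceptional curve, whose fiber has a node $\nu$ that is not a specialization of a node over the generic point of $E$.

Let $\mathcal O$ be the henselization of $Y$ at $p$. Let $\tau\in\mathcal O$ be an equation of $E$, and $xy=q$ an equation of $C_Y$ at $\nu$. Then $q$ is a nonunit that is not divisible by $\tau$. Hence every generic point $\mathfrak p$ of $\operatorname{Spec}\mathcal O/(q)$ lies over $U$, and the corresponding node lies on some $\Sigma_i$.

All these nodes specialize to $\nu$. By (3.4.2), the index $i$ is the same for every $\mathfrak p$. By (3.4.1), $q$ and $\delta_i$ generate the same ideal in every $\mathcal O_{\mathfrak p}$. Since $\mathcal O$ is factorial,
$$w:=\delta_i/q$$
lies in $\mathcal O$, and it is contained in no $\mathfrak p$. Moreover $\tau$ divides $\delta_i$, because $\delta_i\in\mathfrak m$. So $\tau$ divides $w$.

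*Step 3: the contradiction.* Let $V$ be the normalization of one of the rings $\mathcal O/\mathfrak p$. Over $V$ the section $dx\otimes dy$ generates $\mathcal L$, and (3.5.1) reads $s_i=w\cdot dx\otimes dy$. Here $w$ is a nonzero element of the maximal ideal of $V$. Thus $s_i^{-1}$ has a pole, contrary to Lemma 3.6. ∎

## 5. KSBA stability

In this section we work over $\mathbb C$. We use the following criterion [Kol23, 4.54–55].

(∗) If $B$ is smooth, then $f:(X,\Delta)\to B$ is locally stable iff $(X,\Delta+f^*H)$ is semi-log-canonical for every snc divisor $H$, locally on $B$.

We need two lemmas. The first is an analog of (3.4.1).

**Lemma 5.1.** *Let $B$ be a smooth variety, $b\in B$ a closed point, and $Z\subset B$ a closed subset of codimension $\ge4$. Set $U:=B\setminus Z$. Let $\Sigma\to U$ be finite and, étale locally on $U$, a disjoint union of embedded Cartier divisors. Then, after replacing $B$ by an étale neighborhood of $b$, there are nonzero functions $\delta_1,\dots,\delta_m$ on $B$ such that*
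$$\Sigma\simeq\coprod_i\,(\delta_i=0)\cap U.$$

*Proof.* We may work over the henselization $R$ of $B$ at $b$. Set $n:=\dim B$. As $R$ is factorial, it suffices to show that each connected component of $\Sigma$ is embedded.

Let $S,S'$ be irreducible components of $\Sigma$, possibly equal, and $A,A'$ the normalizations of $R$ in their function fields. Then $\hat A\hat\otimes_{\mathbb C}\hat A'$ is a complete local domain of dimension $2n-2$, and $\hat A\otimes_{\hat R}\hat A'$ is its quotient by $n$ elements. By Grothendieck's connectedness theorem [SGA2, XIII.2.1], the spectrum of the quotient remains connected after removing a closed subset of dimension $\le n-4$. So $S\times_US'$ is connected.

The diagonal of $\Sigma\times_U\Sigma$ is open and closed. Hence, if $S$ meets $S'$, then $S\times_US'$ lies in the diagonal. The images of any three components have a common point in $U$, because $\operatorname{codim}Z\ge4$. It follows that meeting is a transitive relation. So any two irreducible components of the same connected component meet, and that component is embedded. ∎

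**Lemma 5.2.** *Let $g:Y\to B$ be a projective, surjective morphism of smooth varieties, with $B$ affine and $d=\dim Y-\dim B$. Let $\Gamma\subset Y$ be a reduced snc divisor, and $A$ a $g$-ample $\mathbb Q$-divisor supported on $\Gamma$. Then, for every closed $Z\subset B$,*
$$H^i_{g^{-1}(Z)}\bigl(Y,\Omega^c_Y(\log\Gamma)(-\lceil A\rceil)\bigr)=0\quad\text{for}\quad i<\operatorname{codim}Z+d-c.$$

*Proof.* Call the sheaf $\mathcal F$. Then
$$\mathcal F^\vee\otimes\omega_Y\simeq\Omega_Y^{\dim Y-c}(\log\Gamma)(\lceil A\rceil-\Gamma).$$
By the relative logarithmic Akizuki–Nakano theorem [AMPW, 2.1.2], $R^jg_*(\mathcal F^\vee\otimes\omega_Y)=0$ for $j>c$. So $Rg_*(\mathcal F^\vee\otimes\omega_Y)$ is represented by a bounded complex of vector bundles in degrees $\le c$. By duality,
$$Rg_*\mathcal F\simeq R\mathcal Hom\bigl(Rg_*(\mathcal F^\vee\otimes\omega_Y),\omega_B\bigr)[-d]$$
is represented by such a complex in degrees $\ge d-c$. Finally, $H^i_Z$ of a vector bundle vanishes for $i<\operatorname{codim}Z$. ∎

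*Proof of Theorem 1.3.* Set $U:=B\setminus Z$. Stable extensions are unique, so we may assume that $B$ is affine. We use the notation of Definition 1.2.

*Step 1: the candidate.* The pair $(X,\Delta)$ is log canonical by (∗). Take a log resolution of a projective closure of $X$ over $B$. As boundary, take the closure of the birational transform of $\Delta$ plus the reduced exceptional divisor over $U$. After further blow-ups over $Z$, every stratum of the boundary meets the preimage of $U$.

Over $U$ this pair has a good minimal model, with canonical model $(X,\Delta)$. By [HX13, 1.1] it has a good minimal model over $B$. Let $\bar f:(\bar X,\bar\Delta)\to B$ be its canonical model. It extends $f$, and $K_{\bar X}+\bar\Delta$ is $\bar f$-ample.

Fix a closed point $b\in Z$ and local coordinates $t_1,\dots,t_n$ at $b$. Set $H:=(t_1\cdots t_n=0)$. By (∗), it remains to show that, over a neighborhood of $b$,
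$$(\bar X,\bar\Delta+\bar f^*H)\ \text{ is log canonical.}\tag{5.3}$$
We may pass to an affine étale neighborhood of $b$ on which the $dt_j$ form a basis of $\Omega^1_B$.

*Step 2: logarithmic forms on the base.* Apply Lemma 5.1 to the pull-back to $U$ of the normalization of $D$. This gives functions $\delta_1,\dots,\delta_m$. Define a sheaf $\Omega'$ on $B$ by the exact sequence
$$0\to\mathcal O_B^m\to\Omega^1_B\oplus\bigoplus_i\mathcal O_B\,\epsilon_i\to\Omega'\to0,\tag{5.4}$$
where the $i$th basis vector maps to $d\delta_i-\delta_i\epsilon_i$.

The map $\phi^*\Omega^1_M\to\Omega^1_U$ extends to
$$\phi^*\Omega^1_M(\log D)\to\Omega'|_U.\tag{5.5}$$
Indeed, each local branch $(q=0)$ of $D$ corresponds to an index $i$, and $\phi^*q=v\delta_i$ for a unit $v$. We send $d\log q$ to $\epsilon_i+d\log v$. This respects the relation $dq=q\,d\log q$ and does not depend on the choice of $q$.

*Step 3: comparing with the toroidal model.* Since $h$ is toroidal,
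$$\Omega_h:=\Omega^1_W(\log\Gamma_W)/h^*\Omega^1_M(\log D)$$
is locally free of rank $d$, with determinant $\mathcal O\bigl(K_W+\Gamma_W-h^*(K_M+D)\bigr)$.

Let $W'$ be the normalized graph of $W\dashrightarrow X_M$, with projections $\alpha$ to $W$ and $\beta$ to $X_M$. Write $D_X$ for the pull-back of $D$ to $X_M$, and set
$$F:=\alpha^*(K_W+\Gamma_W)-\beta^*(K_{X_M}+\Delta_M+D_X).$$
Then $F$ is zero on $W\setminus\Gamma_W$, and $-F$ is $\alpha$-nef. The coefficients of $\alpha_*F$ along $\Gamma_W$ are log discrepancies of $(X_M,\Delta_M+D_X)$, so they are non-negative by (∗). Hence $F\ge0$ by the negativity lemma. So, for sufficiently divisible $r$, the identity on $W\setminus\Gamma_W$ extends to a map
$$\beta^*\mathcal O\bigl(r(K_{X_M/M}+\Delta_M)\bigr)\to\alpha^*(\det\Omega_h)^{\otimes r}.\tag{5.6}$$

Choose a nonzero rational relative $d$-form $\eta$ on $\bar X$. On all birational models of $\bar X$ we use $\Theta:=\eta\wedge dt_1\wedge\dots\wedge dt_n$ to define the canonical divisor.

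Every fiber of $h$ over $M\setminus D$ meets $W\setminus\Gamma_W$. So the generic point of $X$ maps into $W\setminus\Gamma_W$. Choose a resolution $\pi:Y\to\bar X$, obtained by blowing up, such that $Y_U\to W'$ is a morphism. Let $p:Y_U\to W$ and $g:Y\to B$ be the induced maps, and set
$$A:=\pi^*(K_{\bar X}+\bar\Delta).$$
We may assume that there is a reduced snc divisor $\Gamma\subset Y$ containing $p^{-1}(\Gamma_W)$ and the supports of $A$, $g^*H$ and all the $g^*(\delta_i=0)$. We may also assume that $\Gamma$ supports an effective divisor $G$ with $-G$ $\pi$-ample. For $0<\varepsilon\ll1$ the divisor $A-\varepsilon G$ is $g$-ample and has the same round-up as $A$. So the conclusion of Lemma 5.2 holds for $A$.

Pull (5.6) back to $Y_U$. As a section of the source, $\eta^{\otimes r}$ has divisor $rA$. Therefore
$$\eta\in H^0\bigl(Y_U,\ p^*(\det\Omega_h)(-\lceil A\rceil)\bigr).\tag{5.7}$$

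*Step 4: extending $\eta$.* Sending $\epsilon_i$ to $d\log\delta_i$ and using (5.4), we get a complex of vector bundles on all of $Y$,
$$\mathbb L:=\bigl[\mathcal O_Y^m\to\mathcal O_Y^{n+m}\to\Omega^1_Y(\log\Gamma)\bigr],$$
placed in degrees $-2,-1,0$. Its first map is injective, so $\mathbb L$ is quasi-isomorphic to $[g^*\Omega'\to\Omega^1_Y(\log\Gamma)]$. Over $Y_U$, the map (5.5) and pull-back of forms give a morphism of complexes
$$\bigl[p^*h^*\Omega^1_M(\log D)\to p^*\Omega^1_W(\log\Gamma_W)\bigr]\longrightarrow\bigl[g^*\Omega'\to\Omega^1_Y(\log\Gamma)\bigr].$$
Thus we have a morphism $p^*\Omega_h\to\mathbb L|_{Y_U}$ in the derived category. At the generic point it is the identity of $\Omega^1_{\mathbb C(Y)/\mathbb C(B)}$.

Let $\bigwedge^d\mathbb L$ be the graded exterior power, a direct summand of $\mathbb L^{\otimes d}$. Set $\mathcal K:=(\bigwedge^d\mathbb L)(-\lceil A\rceil)$. Taking $d$th exterior powers, (5.7) gives a class
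$$\xi\in\mathbb H^0(Y_U,\mathcal K)$$
whose value at the generic point is $\eta$.

The terms of $\mathcal K$ are sums of the sheaves
$$\textstyle\bigwedge^{j}(\mathcal O_Y^m)\otimes\operatorname{Sym}^{l}(\mathcal O_Y^{n+m})\otimes\Omega^c_Y(\log\Gamma)(-\lceil A\rceil),\qquad j+l+c=d,$$
placed in degree $-2j-l$. Such a sheaf contributes to $\mathbb H^1_{g^{-1}(Z)}(Y,\mathcal K)$ through its local cohomology in degree $1+2j+l$. By (1.3.1),
$$1+2j+l=1+j+(d-c)\le 1+d+(d-c)<\operatorname{codim}Z+d-c.$$
Hence $\mathbb H^1_{g^{-1}(Z)}(Y,\mathcal K)=0$ by Lemma 5.2, and $\xi$ extends to a class in $\mathbb H^0(Y,\mathcal K)$.

*Step 5: log canonicity.* The complex $\mathcal K$ lies in degrees $\le0$, so its $0$th cohomology sheaf is a quotient of $\Omega^d_Y(\log\Gamma)(-\lceil A\rceil)$. By Step 4, near every point of $Y$ the relative form $\eta$ is therefore induced by a section $\tilde\eta$ of $\Omega^d_Y(\log\Gamma)(-\lceil A\rceil)$. The $d\log t_j$ are sections of $\Omega^1_Y(\log\Gamma)$, so
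$$\frac{\Theta}{t_1\cdots t_n}=\tilde\eta\wedge d\log t_1\wedge\dots\wedge d\log t_n$$
is a section of $\omega_Y(\Gamma-\lceil A\rceil)$. This means that
$$K_Y-\pi^*\bigl(K_{\bar X}+\bar\Delta+\bar f^*H\bigr)\ge-\Gamma .$$
Since $\Gamma$ is a reduced snc divisor, (5.3) follows. ∎
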